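\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\S{\mathbb S}
\def\B{\mathbb B}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cP{\mathcal P}
\def\cA{\mathcal A}
\def\cC{\mathcal C}
\def\cT{\mathcal T}
\def\la{\langle}
\def\ra{\rangle}
\def\supp{\operatorname{supp}}

\begin{document}

\title{\bf Nonexistence of Proper Geodesic Lines in $n$-Dimensional Almost Euclidean Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Answering a question of Cohn-Vossen, Bangert proved in 1981 that every complete Riemannian plane has a geodesic which goes to infinity in both directions. We show that this fails in every dimension $n\ge3$, even for conformally flat metrics on $\R^n$ which are arbitrarily close to the Euclidean metric and converge to it, with all derivatives, at infinity. In our examples every geodesic accumulates on each of its own points. Hence the one dimensional asymptotic Plateau problem has no solution for any boundary data. Equivalently, a small potential which vanishes at infinity may have no scattering orbit at a given positive energy.

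The metric is a limit of nontrapping metrics. At each stage we add a remote system of weak lenses which catches a prescribed symplectic ball of outgoing geodesics and sends it back along another prescribed ball. Angular momentum about an axis, which is available exactly when $n\ge 3$, prevents this system from trapping any geodesic.
\end{abstract}

{\small\noindent 2020 {\it Mathematics Subject Classification:} 53C22, 53D25, 37J39.\\
{\it Keywords:} Proper geodesic, asymptotic Plateau problem, scattering, symplectic ball.}

\tableofcontents

\section{Introduction}

A \emph{geodesic line} in a complete Riemannian manifold $M$ is a nonconstant geodesic $\gamma:\R\to M$. It is \emph{proper} if it leaves every compact set both as $t\to+\infty$ and as $t\to-\infty$. We do not ask it to be minimising or embedded. The one dimensional asymptotic Plateau problem asks for proper geodesic lines with given ends. The first question is whether there are any proper geodesic lines at all.

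If $M$ has two ends, a limit of minimising segments gives one. If $M$ has one end, minimisation gives only a ray, whose backward extension need not escape. Cohn-Vossen \cite{CV} raised the problem for planes in 1936, and Bangert \cite{Ba} solved it.

\begin{thm}[Bangert]\label{bangert}
Every complete Riemannian metric on $\R^2$ has a proper geodesic line.
\end{thm}

Refinements for planes are due to Bonk--Lang \cite{BL} and Bangert--Suhr \cite{BS}. Carlotto--De Lellis \cite{CD} prescribed the two ends on asymptotically conical planes of nonnegative curvature. The existence results in higher dimensions use an assumption on curvature, topology or the geometry at infinity. For positive sectional curvature all geodesic lines are proper, by Gromoll--Meyer \cite{GM}. Liu--Zhang--Zhou \cite{LZZ} extended the theorem of \cite{CD} to asymptotically conical metrics on $\R^n$ with positive decay rate and proper exponential maps, for all but countably many opening angles in $(0,\pi/2)$. They point to asymptotically flat metrics, and to orbits escaping in both time directions, as a main motivation.

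As far as we know, it has remained undecided whether Theorem \ref{bangert} itself holds for $n\ge3$. We show that it does not, even for metrics which become Euclidean at infinity. Let $g_0$ be the Euclidean metric.

\begin{thm}\label{main}
Let $n\ge3$, $j\in\mathbb N$ and $\epsilon>0$. There is $f\in C^\infty(\R^n)$, with $\|f\|_{C^j}<\epsilon$ and $\partial^\alpha f(x)\to0$ as $|x|\to\infty$ for every multi-index $\alpha$, such that the complete metric $e^{2f}g_0$ has no proper geodesic line. More precisely, every geodesic line $\gamma$ has the following properties.
\begin{enumerate}
\item[(i)] For every $t_0\in\R$ there are $t_i$ with $|t_i|\to\infty$ and $\gamma(t_i)\to\gamma(t_0)$.
\item[(ii)] Both $\gamma([0,\infty))$ and $\gamma((-\infty,0])$ are unbounded.
\end{enumerate}
\end{thm}

The metric $e^{2f}g_0$ is the Jacobi--Maupertuis metric of the potential $\frac12(1-e^{2f})$ at energy $\frac12$. This gives the following.

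\begin{cor}
For $n\ge3$ there are arbitrarily small smooth potentials $U$ on $\R^n$, tending to zero at infinity with all derivatives, such that no solution of $\ddot x=-\nabla U(x)$ with energy $\frac12$ tends to infinity both in the past and in the future.
\end{cor}

\begin{rem}
(i) The examples have curvature tending to zero, and $\R^n$ is their unique tangent cone at infinity. So the quantitative decay assumed in \cite{LZZ} cannot be replaced by mere convergence to a cone.

(ii) The conclusion is impossible if $|x||\nabla f|<1$ outside a compact set. In that case \eqref{geo} below shows that every geodesic tangent to a large sphere is proper.

(iii) Every point is the origin of a ray. Hence one cannot ask for $t_i\to+\infty$ in Theorem \ref{main}(i).

(iv) Products with a closed manifold $N$ give complete metrics without proper geodesic lines on $\R^n\times N$.
\end{rem}

\subsection{Ideas of the proof of Theorem \ref{main}}

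We add compactly supported conformal factors farther and farther away. Each intermediate metric is nontrapping, so its geodesics form a symplectic manifold $X\cong T^*\S^{n-1}$. We also maintain that no geodesic has both ends pointing in the direction $-e_n$. This direction is reserved for the rays, which cannot be sent back.

\medskip
\emph{Step 1. Build optical elements} (Section 3). A \emph{collector} turns almost all rays from the origin into a parallel beam. A \emph{lens} applies a prescribed symplectic map to this beam. \emph{Prisms} and \emph{bends} lead a part of the beam round a loop.

\medskip
\emph{Step 2. Splice two balls of geodesics} (Section 4). We assemble these elements so that the geodesics of one symplectic ball return along those of another. The difficulty is that a lens has edges, where its action cannot be prescribed and could create trapped geodesics. We arrange that an uncontrolled geodesic can enter the loop only if it has large positive angular momentum about the $x_n$-axis. Reversal changes the sign of the angular momentum, so the other end of such a geodesic does not enter the loop. This is where $n\ge3$ is essential.

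\medskip
\emph{Step 3. Splice all geodesics through a compact set, and iterate} (Section 5). Finitely many splicings make every geodesic through a given compact set pass near it once more. A diagonal argument finishes the proof.

\medskip
Several tools are borrowed. Changing a metric so as to deflect a field of geodesics goes back to Gluck--Singer \cite{GS}. The collector uses the drift of directions caused by potentials of degree zero, studied by Herbst \cite{He}. The lens rests on the density of shears, due to Turaev \cite{Tu} and Berger--Turaev \cite{BT}; see \cite{KPS} for its use in the control of mechanical systems. Section 2 uses Moser's method and the usual rescaling of symplectic balls, see \cite{MS}. Moving small balls one at a time is in the spirit of Katok \cite{Ka}.

\subsection{Notations}

We put $m=n-1\ge2$ and $x=(x',x_n)$. The open Euclidean ball of radius $\rho$ about $x$ is $B(x,\rho)$, and $B_\rho=B(0,\rho)$. An \emph{$f$-geodesic} is an oriented geodesic line of $e^{2f}g_0$, parametrised by Euclidean arc-length. It satisfies
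\begin{equation}\label{geo}
\ddot x=\nabla f-\la\nabla f,\dot x\ra\dot x .
\end{equation}
To \emph{magnify} $f$ by $R$ is to replace it by $f(\cdot/R)$. A \emph{ball} in a symplectic manifold of dimension $2m$ is a symplectic embedding of a closed round ball $\B\subset\R^{2m}$ centred at $0$; we sometimes identify it with its image. For $z=(y,p)\in\R^{2m}$ we write
$$\bar z=(y,-p),\qquad J(z)=y_1p_2-y_2p_1 .$$

\section{Geometry of the space of geodesics}

The space of oriented straight lines $t\mapsto q+t\theta$ is
$$X=\{(\theta,q):\theta\in\S^m,\ q\perp\theta\}\cong T^*\S^m .$$
Put $J(\theta,q)=q_1\theta_2-q_2\theta_1$, so that $|J|\le|q|$, and let $L=\{\theta=-e_n\}$.

We call $f\in C_c^\infty(\R^n)$ \emph{tame} if no half of an $f$-geodesic is bounded. Then every $f$-geodesic is straight near both ends. Its \emph{deflection} is the angle between its initial and final directions. An end which goes to infinity in the direction $-e_n$ is a \emph{south end}.

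We identify an $f$-geodesic with the line containing its forward end. This identifies the space of $f$-geodesics, with its canonical symplectic form, with $X$. Reversal of orientation is an anti-symplectic involution $\sigma_f$ of $X$. Outside a compact set it equals $\sigma_0(\theta,q)=(-\theta,q)$.

\begin{defn}
A \emph{normalisation} of a tame $f$ is a symplectomorphism $k$ of $X$ such that
$$k\sigma_f=\sigma_0k,\qquad k(L)=L,$$
and $k(\theta,q)=(\theta,q+\nabla\psi(\theta))$ outside a compact set, for some $\psi\in C^\infty(\S^m)$. We call $f$ \emph{admissible} if it is tame and has a normalisation.
\end{defn}

The function $0$ is admissible. If $f$ is admissible, then $L\cap\sigma_fL=\emptyset$, so no $f$-geodesic has two south ends.

Let $f,f'$ be tame, with $\supp f\subset B_\rho$ and $f'=f$ on $B_\rho$. We then call $f'$ an \emph{extension of $f$ beyond $B_\rho$}. An $f$-geodesic $\ell$ with $|q|<\rho$ meets $B_\rho$ in one arc, and this arc lies on a unique $f'$-geodesic $\pi(\ell)$. The map $\pi:\{|q|<\rho\}\to X$ is a symplectic immersion, and $\pi\sigma_f=\sigma_{f'}\pi$. Our aim is to make $\pi$ far from injective.

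\subsection{Symplectic balls}

For $r>0$ put
$$X_*=\{\theta\ne\pm e_n\},\qquad X_r=X_*\cap\{|q|>r\}.$$
These sets are connected since $m\ge2$. Balls $\iota_1,\dots,\iota_N$ in $X$ are \emph{separated} if the $2N$ images of $\iota_i$ and $\sigma_0\iota_i$ are pairwise disjoint.

\begin{lem}\label{balls}
Let $\Omega$ be a nonempty connected open subset of a cotangent bundle, invariant under the fibre dilations by factors $\ge1$.
\begin{enumerate}
\item[(i)] $\Omega$ contains balls of every radius, and any two of the same radius are isotopic through balls in $\Omega$.
\item[(ii)] Let $\Omega=X_*$ or $X_r$. Any two separated systems in $\Omega$ with the same radii are related by a Hamiltonian diffeomorphism which is compactly supported in $\Omega$ and commutes with $\sigma_0$. In particular, such a diffeomorphism moves a given separated system into disjoint shells $\{r_{i-1}<|q|<r_i\}$, in any prescribed order.
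\end{enumerate}
\end{lem}

\begin{proof}
Let a dot denote fibre dilation. For a ball $\iota$ in $\Omega$, the maps
\begin{equation}\label{dil}
\iota^t(z)=t^{-2}\cdot\iota(tz),\qquad 0<t\le1,
\end{equation}
form an isotopy of balls in $\Omega$. The same formula turns a small ball into a ball of any larger radius. Given two balls, their restrictions to $t\B$ are isotopic in $\Omega$ for small $t$, because $\Omega$ and the linear symplectic group are connected. Dilating this isotopy by $t^{-2}$ proves (i).

In (ii) we move the centres so that they and their $\sigma_0$-images stay distinct. Dilations commute with $\sigma_0$, so we get an isotopy of separated systems. It is generated by a Hamiltonian $H$ on the moving balls. Cut $H$ off near these balls and extend it by $-H\circ\sigma_0$ near their $\sigma_0$-images. The resulting flow is as required. For the last assertion, dilate small balls centred at points with distinct values of $|q|$.
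\end{proof}

The composition of a normalisation with a diffeomorphism from (ii) is again a normalisation.

\subsection{Continuation of normalisations}

\begin{lem}\label{moser}
Let $f$ have a normalisation $k$, let $0<r<r'$, and put
$$W=k^{-1}\{|q|\le r\},\qquad W'=k^{-1}\{|q|<r'\}.$$
Assume $W'\subset\{|q|<\rho\}$. Let $f_s$, $s\in[0,1]$, be a smooth family of extensions of $f_0=f$ beyond $B_\rho$, supported in a fixed compact set, with associated maps $\pi_s$. Suppose that for every $s$:
\begin{enumerate}
\item[(a)] no $f_s$-geodesic has two south ends;
\item[(b)] $\pi_s$ is injective on $W'$, and $\pi_s^{-1}(L)\cap W'=L\cap W'$.
\end{enumerate}
Then $f_1$ has a normalisation $k_1$ with $k_1\pi_1=k$ on $W$.
\end{lem}

\begin{proof}
Write $\sigma^s=\sigma_{f_s}$. The vector field $Z_s=(\partial_s\sigma^s)\circ\sigma^s$ is symplectic and compactly supported. Since $m\ge2$, it has a compactly supported Hamiltonian $G_s$. From $\sigma^s\sigma^s=\mathrm{id}$ we get $(\sigma^s)_*Z_s=-Z_s$, that is, $G_s\circ\sigma^s=G_s$. Differentiation shows that the flow $\Psi_s$ of a Hamiltonian $H_s$ satisfies $\Psi_s\sigma_f=\sigma^s\Psi_s$ if
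\begin{equation}\label{equiv}
H_s+H_s\circ\sigma^s=G_s .
\end{equation}

As $W'$ is simply connected, the isotopy $\pi_s|_{W'}$ is generated by a Hamiltonian $H_s^0$ on $\pi_s(W')$. Since $\pi_s\sigma_f=\sigma^s\pi_s$, we can choose the additive constant so that $H^0_s$ satisfies \eqref{equiv}. By (b), the set $L\cap\pi_s(W')=\pi_s(L\cap W')$ is connected and the vector field of $H_s^0$ is tangent to it. So $H^0_s$ equals a constant $c_s$ there, and equals $G_s-c_s$ on $\sigma^sL\cap\pi_s(W')$.

By (a), $L$ and $\sigma^sL$ are disjoint. A partition of unity therefore gives a smooth family $H_s^1$ on $X$ which equals
$$H_s^0\text{ near }\pi_s(W),\qquad c_s\text{ on }L,\qquad G_s-c_s\text{ on }\sigma^sL,\qquad -c_s\theta_n\text{ outside a compact set}.$$
The function $H_s=\frac12(H^1_s+G_s-H^1_s\circ\sigma^s)$ has the same four properties and satisfies \eqref{equiv}. Its flow $\Psi_s$ is complete, preserves $L$ and equals $\pi_s$ on $W$. Outside a compact set it is a fibre translation by a gradient. Take $k_1=k\Psi_1^{-1}$.
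\end{proof}

\section{Conformal perturbations of the Euclidean metric}

We use two elementary facts. First, if $E$ has no critical point, its gradient lines are geodesics of $|\nabla E|^2g_0$.

Second, fix $R>0$, an oriented reference line and a hyperplane orthogonal to it. The \emph{state} of a nearly parallel line is the point $(y,p)\in\R^{2m}$ such that the line meets the hyperplane at $Ry$ and its direction has component $p/R$ along the hyperplane. These are symplectic coordinates. As $R\to\infty$, free flight over a distance $tR^2$ tends to the \emph{drift} $(y,p)\mapsto(y+tp,p)$.

Suppose that $f$ takes an open family of parallel lines to parallel lines, inducing a diffeomorphism $\kappa$ of cross-sections. For $R=1$, the induced map $(F_1,F_2)$ of states sends $(y,0)$ to $(\kappa(y),0)$. After magnification by $R$ the induced map is
\begin{equation}\label{parax}
\big(F_1(y,p/R),\,RF_2(y,p/R)\big)\longrightarrow\big(\kappa(y),\,\partial_pF_2(y,0)p\big)\qquad\text{in }C^1_{\rm loc}.
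\end{equation}
The limit is symplectic, so it is the cotangent lift of $\kappa$.

\subsection{Collectors}

\begin{lem}\label{collector}
Let $\Theta\subset\S^m\setminus\{-e_n\}$ be compact and $\epsilon>0$. There is $f\in C_c^\infty(\R^n\setminus\{0\})$ with $|f|<\epsilon$, invariant under $O(m)$ and vanishing on a cone about the negative $x_n$-axis, such that the following hold for all $s\in[0,1]$.
\begin{enumerate}
\item[(a)] $(|x|^2)''\ge1$ along every $sf$-geodesic.
\item[(b)] An $sf$-geodesic with a south end at distance $d$ from the axis does not meet $B_{d/2}$ and has no second south end.
\item[(c)] For $\theta$ in a neighbourhood of $\Theta$, the $f$-geodesic leaving $0$ in the direction $\theta$ ends along the line $(\kappa(\theta),0)+\R e_n$, in the direction $e_n$. Here $\kappa$ is an embedding and $\kappa(\theta)$ is a positive multiple of $\theta'$.
\end{enumerate}
\end{lem}

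\begin{proof}
Fix a closed cap of radius $\eta<1$ about $-e_n$, disjoint from $\Theta$. We first show that (a) and (b) hold for any $O(m)$-invariant $f$ which vanishes on the cone over this cap and satisfies
\begin{equation}\label{small}
|f|+|x||\nabla f|\le\epsilon',
\end{equation}
where $\epsilon'$ is small in terms of $\eta$. Property (a) is immediate from \eqref{geo}. For (b), follow the geodesic from its south end. If $d=0$, it is the axis. Otherwise scale so that $d=1$. The geodesic is straight up to height $-\cot\eta$. By \eqref{geo} and \eqref{small} it stays $C^1$-close to this straight line up to height $1$. By (a), it passes its unique closest point to $0$ on the way, with velocity near $e_n$. A second south end would force this velocity to be near $-e_n$. This proves (b).

We now define $f=\log|\nabla E|$. Flatten $\overline{B_{1/2}}$ near $e_n/2$ to a smooth convex body of revolution $\mathcal K\subset\overline{B_{1/2}}$ whose boundary contains a horizontal disc. Put $E_1=\frac12+\operatorname{dist}(\cdot,\mathcal K)$ and $w=E_1-|x|$. For $|x|\ge1$ let
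$$E=|x|+\zeta(|x|)\,w,$$
where the cut-off function $\zeta$ is $0$ near $1$ and is $1$ on $[2,\infty)$. Since $|x|$ and $E_1$ have unit gradients,
$$|\nabla E|^2-1=-\zeta(1-\zeta)|\nabla w|^2+2w\la\nabla\zeta,\nabla|x|+\zeta\nabla w\ra+w^2|\nabla\zeta|^2 .$$
As the flattened part shrinks, $w\to0$ in $C^1$ on $\{1\le|x|\le2\}$, while $w$ stays bounded in $C^2$. So we can arrange \eqref{small} for $|x|\ge1$. Also $w=0$ outside a thin cone about $e_n$. The gradient lines which start in a small cap $D\subset\S^m$ about $e_n$ end up vertical.

For $0<|x|\le1$ let
$$E=|x|\exp\big(\chi(\log|x|)\,u(x/|x|)\big).$$
Here $u$ is a function of $\theta_n$ which vanishes on the cap about $-e_n$ and has positive derivative elsewhere, and $0\le\chi\in C_c^\infty((-\infty,0))$. If $\chi$ is small in $C^2$, then \eqref{small} holds. Along gradient lines,
$$\frac{d\theta}{d\log|x|}=\frac{\chi\nabla u}{1+\chi'u}.$$
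If moreover $\int\chi$ is large, this flow carries a neighbourhood of $\Theta$ into $D$. Gradient lines stay in their meridian half-planes and do not meet. This gives (c).
\end{proof}

We call this $f$ a \emph{collector}. Magnify it by $R$. Send a line $(\theta,q)$ of the inner Euclidean region to the state, on the hyperplane $x_n=0$, of the line along which it finally leaves. The computation \eqref{parax} shows that this map converges in $C^1_{\rm loc}$ to a symplectic embedding $\Lambda$, defined for $\theta$ near $\Theta$ and all $q$. By symmetry,
\begin{equation}\label{Lambda}
J\circ\Lambda=J,\qquad\text{and the coordinate $y_1$ of $\Lambda(\theta,q)$ has the sign of $\theta_1$.}
\end{equation}

\subsection{Prisms and bends}

For a unit vector $v\in\R^m$, let $\cC(v)$ be the closed convex cone of half-angle $10^\circ$ about $v$.

\begin{lem}\label{prism}
For small $\delta>0$ let $b=(\delta v,\sqrt{1-\delta^2})$. There is $f$, supported in a fixed compact subset of $\{0\le x_n\le1\}$, with $\|f\|_{C^2}=O(\delta)$ and the following properties.
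\begin{enumerate}
\item[(a)] If the final direction of an $f$-geodesic is $b$, the horizontal part of its initial direction lies in $\cC(v)$.
\item[(b)] The lines of direction $e_n$ passing near $0$ leave in the direction $b$. The one through $0$, called \emph{central}, stays in the plane spanned by $v$ and $e_n$.
\item[(c)] If the initial direction is $e_n$, the horizontal part of the final direction is within $O(\delta^2)$ of the set $\delta v-\cC(v)$.
\end{enumerate}
For every $s\in[0,1]$, $sf$ is tame and all its deflections are $O(\delta)$.
\end{lem}

\begin{proof}
Take a smooth nondecreasing $F$ with $F=0$ on $(-\infty,-1]$ and $F(t)-F(-t)=t$. Take a radial $u\in C_c^\infty(\R^m)$ with $u=2$ near $0$ and $|\nabla u|\le\sin10^\circ$. Put
$$\psi(y)=F\big(\la y,v\ra-u(y)\big)-F\big(-\la y,v\ra-u(y)\big).$$
Then $\psi=0$ near $0$ and $\psi=\la y,v\ra$ off $\supp u$. Moreover $\nabla\psi\in\cC(v)$, since it is a nonnegative combination of $v-\nabla u$ and $v+\nabla u$.

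For small $\delta$, the method of characteristics gives a smooth solution $E_\delta$ of $|\nabla E_\delta|=1$ on $\{|x_n|\le2\}$, with $E_\delta(y,0)=\delta\psi(y)$ and $\partial_nE_\delta>0$. The difference $\la x,b\ra-E_\delta$ is supported in a fixed compact set and is $O(\delta)$ in $C^3$. Let $\zeta$ be smooth, with $\zeta=0$ for $x_n\le0$ and $\zeta=1$ for $x_n\ge1$. Put
$$E=E_\delta+\zeta(x_n)\big(\la x,b\ra-E_\delta\big),\qquad f=\log|\nabla E|,$$
and extend $f$ by zero. The geodesics with final direction $b$ are exactly the gradient lines of $E$. They enter at $(y,0)$ with horizontal velocity $\delta\nabla\psi(y)$. This gives (a) and, by symmetry, (b).

The change of velocity across the slab is $O(\delta)$-Lipschitz in the initial data. Comparing a vertical line with the gradient line through the same point gives (c). The last assertion follows from \eqref{geo}.
\end{proof}

We call this $f$ a \emph{prism}. Property (a) says that the turn from $e_n$ to $b$ is extremal: the directions which the prism can send to $b$ form a corner at $e_n$.

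\begin{lem}\label{bend}
Let $b,b'$ be unit vectors spanning a plane $\Pi$, let $\beta\in(0,\pi)$ be their angle, and let $\eta>0$. There is $f\in C_c^\infty(\R^n)$ with $|f|<\eta$ which takes the line $\R b$ to the line $\R b'$, and all nearby lines of direction $b$ to lines of direction $b'$. For every $s\in[0,1]$, $sf$ is tame and its deflections are at most $\beta+\eta$. If a deflection exceeds $\eta$, then the initial and final directions make angles at most $\eta$ with $\Pi$.
\end{lem}

\begin{proof}
Take $N$ prisms, each turning its central geodesic by $\beta/N$ within $\Pi$. Place them one after another along this geodesic, with equal long gaps, and translate so that its first and last lines meet at $0$. The assertion about parallel lines follows from Lemma \ref{prism}(b).

Each prism deflects any geodesic by at most $C/N$. As the gaps grow, the rescaled prisms converge to $N$ points on a circular arc shorter than a half circle. Among three successively visited prisms the second lies between the other two, since otherwise the geodesic would turn there by almost $\pi/2$ or more. So the prisms are visited in monotone order, and $sf$ is tame. The directions of the increasing chords of the arc lie in an interval of length $\beta$. Hence a deflection is at most $\beta+2C/N+o(1)$. A geodesic which meets two prisms has initial and final directions within $C/N+o(1)$ of $\Pi$. Any other geodesic is deflected by at most $C/N$. Take $N$ large, and then the gaps large.
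\end{proof}

We call this $f$ a \emph{bend}.

\subsection{Lenses}

A \emph{kick} is a map $K_\varphi(y,p)=(y,p+\nabla\varphi(y))$. A \emph{horizontal shear} is a map $(y,p)\mapsto(y+\nabla\varphi(p),p)$. We use the following known result.

\begin{thm}[\cite{Tu}; {\cite[Corollaries 1.1 and 1.2]{BT}}]\label{turaev}
Every compactly supported Hamiltonian diffeomorphism of $\R^{2m}$ can be approximated, uniformly on any given compact set, by finite compositions of kicks and horizontal shears.
\end{thm}

For $V\in C_c^\infty((0,1)\times\R^m)$, let $\Phi_V$ be the time-one map of $\dot y=p$, $\dot p=-\nabla_yV(t,y)$. The point of the next lemma is that $C_1$ does not depend on $\lambda$.

\begin{lem}\label{lens}
Let $h$ be a compactly supported Hamiltonian diffeomorphism of $\R^{2m}$. Let $\varphi\in C_c^\infty(\R^m)$, let $Y\subset\R^m$ be compact, and let $\epsilon>0$. There is $C_1$ such that for every $\lambda>0$ some $V\in C_c^\infty((0,1)\times\R^m)$ satisfies
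$$|\Phi_V^{-1}-hK_\varphi|<\epsilon\ \text{ on }Y\times\{|p|\le\lambda\},\qquad|J\circ\Phi_V-J|\le C_1\ \text{ on }\R^{2m}.$$
\end{lem}

\begin{proof}
Let $G$ be the group generated by the kicks with compactly supported potentials and by $\mathcal R(y,p)=(p,-y)$. It contains the horizontal shears with compactly supported potentials. By Theorem \ref{turaev} and a cut-off, $h$ is a limit of elements of $G$, uniformly on any given compact set. A commutator trick makes the approximation uniform on the unbounded set $Y\times\R^m$.

Let $B$ be a round ball containing $\supp h$. Choose a horizontal shear $T\in G$ which translates $B$ off $Y\times\R^m$. Choose a kick $K\in G$ which translates $T(B)$ off the support of $T$. The map $c=K^{-1}T^{-1}KT$ is the identity if $|y|$ or $|p|$ is large, and it equals $T$ on $B$. Since $ch^{-1}c^{-1}$ is supported in $c(B)$, we have
$$hch^{-1}c^{-1}=h\quad\text{on }Y\times\R^m.$$
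Let $B'$ be a closed round ball with $\supp c\cup\supp h$ in its interior, and let $w_0\in G$ approach $h$ uniformly on $B'$. Eventually $w_0(B')$ contains the supports of both $w_0cw_0^{-1}$ and $hch^{-1}$. For $z\in B'$, the point $w_0cw_0^{-1}(w_0z)=w_0(cz)$ is close to $hch^{-1}(hz)$. So $w_0cw_0^{-1}\to hch^{-1}$ uniformly on $\R^{2m}$. Hence we can fix $w=w_0cw_0^{-1}c^{-1}\in G$ with $|w-h|<\epsilon/2$ on $Y\times\R^m$.

Write $(wK_\varphi)^{-1}$ as a word in kicks and $\mathcal R^{\pm1}$, with at least one factor $\mathcal R^{\pm1}$. Two drifts of duration $t>0$, with the kick $p\mapsto p+\beta y$ between them, have a matrix with upper right entry $2t+\beta t^2$. Choose $\beta$ so that this entry is $\pm1$. One more linear kick on each side then gives $\mathcal R^{\pm1}$. Thus $(wK_\varphi)^{-1}$ is a composition of forward drifts of total duration $1$, kicks with potentials proportional to $|y|^2$, and kicks with compactly supported potentials $\varphi_1,\dots,\varphi_N$. Put
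$$C_1=\sum_i\sup|y||\nabla\varphi_i|.$$
Given $\lambda$, cut the quadratic potentials off radially outside a large ball, and replace each kick by a sufficiently short smooth pulse. The resulting $V$ satisfies the first estimate. Drifts and radial potentials conserve $J$, which gives the second.
\end{proof}

The \emph{lens} defined by $V$ and $R$ is the conformal factor $f$ given by
$$e^{2f}=1-2R^{-2}V(x_n/R^2,\,x'/R).$$
Its geodesics are the trajectories of energy $\frac12$ in the potential $R^{-2}V(x_n/R^2,x'/R)$. The horizontal force is $O(R^{-3})$ and the vertical force is $O(R^{-4})$. So the lens changes the direction of any geodesic by $O(1/R)$. As $R\to\infty$, the induced map from states on $x_n=0$ to states on $x_n=R^2$ converges to $\Phi_V$ uniformly on compact sets, and its inverse converges to $\Phi_V^{-1}$ in the same sense.

\section{Existence of splicing extensions}

\begin{prop}\label{splice}
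Let $f$ have a normalisation $k$, let $r_0>0$, and put $W=k^{-1}\{|q|\le r_0\}$ and $\sigma=\sigma_f$. Let $\iota_\pm:\B\to X$ be balls such that $\iota_+(\B)\subset W\setminus L$ and $k\iota_-$ is a separated ball in $X_{r_0}$. Let $\B'$ be a smaller concentric ball in $\B$. For all large $\rho$, all $j\in\mathbb N$ and all $\epsilon>0$, there is an extension $f'$ of $f$ beyond $B_\rho$, with $\|f'-f\|_{C^j}<\epsilon$ and with a normalisation $k'$, such that
\begin{enumerate}
\item[(i)] $k'\pi=k$ on $W$;
\item[(ii)] $\pi\iota_+(\B')\subset\pi\sigma\iota_-(\B)$ and $\pi\sigma\iota_-(\B')\subset\pi\iota_+(\B)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $r_1>r_0$ such that $k\iota_-$ still lies in $X_{r_1}$, and put $W'=k^{-1}\{|q|<r_1\}$. Let $\rho$ be so large that $\supp f\subset B_\rho$ and $W'\cup\iota_-(\B)\subset\{|q|<\rho\}$. All optical elements below are taken smaller than $\epsilon/2$ in $C^0$. The parameter $R$ is chosen last.

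\medskip
\emph{Step 1. Two tubes to infinity.}
For $t>0$ put
$$\cT_\pm(t)=\{J>t,\ \pm\theta_1>1/2\}\subset X_t .$$
These sets are connected and invariant under dilations by factors $\ge 1$. Their images under $\sigma_0$ lie in $\{J<0\}$.

By Lemma \ref{balls}(i), $k\iota_+$ is isotopic in $X\setminus L$ to a ball in $\cT_+(1)$. Let $\Gamma$ be an open neighbourhood of the trace of this isotopy, relatively compact in $X\setminus L$. Take $t>r_1$ with $\Gamma\subset\{|q|<t\}$. By Lemma \ref{balls}(ii) we may change $k$, without changing it on $W'$, so that $k\iota_-(\B)\subset\cT_-(t)$. Put
$$U_+=k^{-1}\big(\Gamma\cup\cT_+(1)\big),\qquad U_-=k^{-1}\big(\cT_-(t)\big).$$
Then
\begin{equation}\label{disj}
U_-\cap\sigma U_-=\emptyset,\qquad(U_-\cup\sigma U_-)\cap(U_+\cup W'\cup L)=\emptyset .
\end{equation}
Outside a compact set, $k$ preserves $\theta$ and changes $J$ by a bounded amount. Hence the directions occurring in $U_\pm$ lie in a compact set $\Theta\subset\S^m\setminus\{-e_n\}$, and there is $r>\rho$ with
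\begin{equation}\label{tails}
U_\pm\cap\{|J|\ge r\}\subset\{J\ge r,\ \pm\theta_1>0\}.
\end{equation}
Using the dilation \eqref{dil} in $\cT_\pm$, we see that $\iota_\pm$ is isotopic in $U_\pm$ to a ball in $\{J>r\}$.

Fix a collector for $\Theta$, with limit map $\Lambda$. In $\R^{2m}$ put
$$\Omega_\pm=\{J>r,\ \pm y_1>0\},\qquad O_\pm=\Lambda(U_\pm)\cup\Omega_\pm .$$
By \eqref{Lambda}, \eqref{disj} and \eqref{tails}, the open sets $O_+$ and $O_-$ are disjoint. By Lemma \ref{balls}(i) applied to $\Omega_\pm$,
\begin{equation}\label{isot}
\text{$\Lambda\iota_\pm$ is isotopic in $O_\pm$ to every ball of the same radius in $\Omega_\pm$.}
\end{equation}

\medskip
\emph{Step 2. The loop.}
For small $\delta>0$ put
$$b_+=e_n+\delta e_2,\qquad b_-=e_n+\delta e_2+2\delta e_1 .$$
Their horizontal parts have directions $v_+=e_2$ and $v_-=(2e_1+e_2)/\sqrt5$. The plane $\Pi$ spanned by $b_\pm$ contains $e_1$ but not $e_n$.

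Take prisms turning $e_n$ into the directions of $b_\pm$. Translate them horizontally so that their central geodesics leave along the lines $y_\pm+\R b_\pm$, where $y_\pm=N(\pm e_1-e_2)$ and $N$ is large. We call their sum the \emph{splitter}. For large $N$ it is tame with deflections $O(\delta)$, as are its multiples by $s\in[0,1]$, and no nearly vertical geodesic meets both prisms.

Magnify the splitter by $\mu R$, where $\mu\ge1$, and translate it by $R^2e_n$. Its central geodesics pass through the points
$$x_\pm=R^2e_n+\mu Ry_\pm+R^2b_\pm .$$
For large $R$, $x_--x_+$ is a positive multiple of $e_1$. At $x_+$ place a bend turning the direction of $b_+$ into $e_1$. At $x_-$ place a bend turning $e_1$ into the direction of $-b_-$. Magnify both by $\mu R$. We choose their parameter $\eta<1/10$ to be less than a quarter of the angles which $e_n$ and $e_n+b_\pm$ make with $\Pi$. Let $\cS$ and $\cP_\pm$ be balls, centred at $R^2e_n$ and $x_\pm$, which contain the splitter and the bends and whose radii are constant multiples of $R$.

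Let $Y_\pm$ be closed discs whose interiors contain the horizontal projections of the two prisms, in the coordinate $y=x'/R$. We have $J(y_+,p)=N(p_1+p_2)$ and $J(y_-,p)=N(p_1-p_2)$. These are at least $cN|p|$ on $\cC(v_+)$ and on $\cC(v_-)$ respectively. So if $N$ is large, then for every $\mu\ge1$,
\begin{equation}\label{pos}
Y_\pm\subset\{\pm y_1>0\},\qquad J(y,p)\ge|p|\ \text{ on }Y_\pm\times\cC(v_\pm).
\end{equation}

We measure the states of upward lines relative to the $x_n$-axis, on the hyperplane $x_n=R^2$. The central geodesic of the first prism goes round both bends and comes back down through the second prism. To the state of a nearby upward line assign the state of the reversal of the line along which it comes back. By \eqref{parax}, this map $\tau_R$ converges, on a neighbourhood of the central state, to an anti-symplectic embedding $\tau$. Indeed, $\tau$ is a composition of cotangent lifts, drifts and a reversal. Changing $\mu$ conjugates $\tau$ by a dilation of $\R^{2m}$. So we can fix $\mu$ so large that the domain of $\tau$ contains a ball $j_+:\B\to Y_+\times\R^m$, and that the ball
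$$j_-(z)=\tau j_+(\bar z)$$
lies in $Y_-\times\R^m$.

Now consider any geodesic which enters $\cS$ with direction $e_n+o(1)$ and then goes to $\cP_\pm$. It leaves $\cS$ with direction within $C/R$ of that of $b_\pm$, so it passes through a prism. Since $e_1\notin\cC(v_-)$ and $-e_1\notin\cC(v_+)$, Lemma \ref{prism}(c) shows that for small $\delta$ this is the prism with the sign $\pm$. Compare it with the geodesic having the same exit point and exactly the direction of $b_\pm$. Their initial directions differ by at most $C_0/R$. By Lemma \ref{prism}(a), for large $R$ its state lies in
\begin{equation}\label{acc}
\cA_\pm=Y_\pm\times\big(\cC(v_\pm)+\{|p|\le C_0\}\big).
\end{equation}
The constant $C_0$ depends only on the choices made in this step. We enlarge it so that $j_\pm(\B)\subset\cA_\pm$.

\medskip
\emph{Step 3. The lens and the definition of $f'$.}
Take $\varphi\in C_c^\infty(\R^m)$ whose gradient on $Y_\pm$ is a large constant multiple of $v_\pm$. Then
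$$K_\varphi(\cA_\pm)\subset Y_\pm\times\{p\in\cC(v_\pm):|p|\ge r+1\}.$$
By \eqref{pos}, this set has positive distance from the complement of $\Omega_\pm$. By \eqref{isot} and isotopy extension, there is a Hamiltonian diffeomorphism $h$, compactly supported in $O_+\cup O_-$, with
$$hK_\varphi j_\pm=\Lambda\iota_\pm .$$
It preserves each $O_\pm$. So $hK_\varphi(\cA_\pm)$ has positive distance from the complement of $O_\pm$.

Apply Lemma \ref{lens} with $Y=Y_+\cup Y_-$ and an error smaller than these two distances. On $\cA_\pm$ we have $J\to+\infty$ as $|p|\to\infty$. Choose $\lambda$ so large that $j_\pm(\B)\subset\{|p|\le\lambda\}$ and $J>r+C_1$ on $\cA_\pm\cap\{|p|\ge\lambda\}$. Use the first estimate of the lemma for $|p|\le\lambda$ and the second for $|p|\ge\lambda$. We obtain $V$ with
\begin{equation}\label{key}
\Phi_V^{-1}(\cA_\pm)\subset\Lambda(U_\pm)\cup\{J>r\}.
\end{equation}
Moreover, $\Phi_V^{-1}j_\pm$ is uniformly as close to $\Lambda\iota_\pm$ as we wish.

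Let $f'$ be the sum of $f$, the collector magnified by $R$, the lens, the splitter and the two bends. For large $R$ their supports are disjoint, $f'=f$ on $B_\rho$, and $\|f'-f\|_{C^j}<\epsilon$. Let $\cO$ be a ball about $0$ which contains the collector. We take its radius to be a constant multiple of $R$, larger than the radius of $\cS$ and the width of the lens. We call $\cO,\cS,\cP_+,\cP_-$ the \emph{stations}.

\medskip
\emph{Step 4. The geodesics of $f'$.}
Let $f^\cO$ be the sum of $f$ and the magnified collector. The collector vanishes on a ball $B_{cR}$. By Lemma \ref{collector}(a), $f^\cO$ is tame, and an $f^\cO$-geodesic meets $B_{cR}$ in at most one arc. So each $f$-geodesic with $|q|<cR$ has a continuation to an $f^\cO$-geodesic, and distinct ones have distinct continuations.

Fix $A\ge\rho$. If an $f^\cO$-geodesic with a south end meets $B_A$, this end is within $2A$ of the axis, by Lemma \ref{collector}(b). For large $R$ it therefore misses the support of the collector. An $f^\cO$-geodesic missing $B_A$ is a geodesic of the collector alone. Since $f$ is admissible, we conclude:
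\begin{equation}\label{south}
\parbox{.86\textwidth}{no $f^\cO$-geodesic has two south ends, and the continuation of an $f$-geodesic $\ell$ with $|q|<A$ has a south forward end if and only if $\ell\in L$.}
\end{equation}
The collector conserves angular momentum. So an $f^\cO$-geodesic with $|J|>\rho$ misses $B_\rho$, and its reversal has the opposite value of $J$.

A \emph{visit} of an $f'$-geodesic is a maximal arc in $\cO$, which we regard as an $f^\cO$-geodesic. Between stations, directions change by $O(1/R)$. Lemma \ref{bend} and the smallness of $\delta$ give three rules.
\begin{itemize}
\item None of $\cS,\cP_+,\cP_-$ sends a geodesic back to the station from which it came.
\item $\cS$ does not send a geodesic from $\cP_\pm$ to $\cP_\mp$.
\item A geodesic which reaches $\cP_\pm$ from $\cO$, or with direction $e_n$, is deflected by at most $\eta$ and meets no further station.
\end{itemize}
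The last rule holds because such a direction is not close to $\Pi$. These rules also apply to reversed geodesics. Hence a half geodesic with no visit escapes to infinity, and the only routes from one visit to the next are
$$\cO\to\cS\to\cP_\pm\to\cP_\mp\to\cS\to\cO .$$
We say that an end of a visit has \emph{type} $\pm$ if the geodesic, followed out through this end, goes next to $\cS$ and then to $\cP_\pm$. Thus two consecutive visits face each other with one end of type $+$ and one end of type $-$.

A geodesic running from $\cO$ to $\cS$ has states on $x_n=0$ and $x_n=R^2$ which are bounded independently of $R$. If it leaves through an end of type $\pm$, the second state lies in $\cA_\pm$, by \eqref{acc}. By \eqref{key}, for large $R$ the first state lies in a fixed compact subset of $\Lambda(U_\pm)\cup\{J>r\}$. The part of this subset in $\{J\le r\}$ is compact in $\Lambda(U_\pm)$. The $C^1_{\rm loc}$ convergence to $\Lambda$ now gives a constant $A$ such that, for large $R$:
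\begin{equation}\label{typed}
\parbox{.86\textwidth}{a visit oriented towards an end of type $\pm$ either has $J>r$, or is the continuation of some $\ell\in U_\pm$ with $|q|<A$.}
\end{equation}
By \eqref{tails}, it has $J>-r$ in both cases.

Call a visit \emph{terminal} if one of its ends has type $-$.

\medskip\noindent
\emph{Claim. The other end of a terminal visit has no type. A terminal visit has no south end, and it is not the continuation of an element of $W'$.}

\medskip
Orient the visit towards its end of type $-$. Suppose first that $J>r$. Then the reversal has $J<-r$, so its forward end has no type. The visit misses $B_\rho$, so it does not come from $W'$. It has no south end, because $J=0$ on $L$.

Otherwise the visit continues some $\ell\in U_-$. If the other end had a type, \eqref{typed} would give $\sigma\ell\in U_+\cup U_-$ or $J(\sigma\ell)>r$. The first case contradicts \eqref{disj}. The second gives $J(\ell)<-r$, which contradicts \eqref{tails}. The remaining assertions follow from \eqref{disj} and \eqref{south}. This proves the claim.

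\medskip
Of two consecutive visits one is terminal, and it has no other neighbouring visit. So every $f'$-geodesic has at most three visits, and at most one of them is not terminal. It follows that $f'$ is tame and that $\pi$ is injective on $W'$.

Next follow a geodesic from a south end. It cannot reach the lens or $\cS$ before $\cO$, by the choice of the radius of $\cO$. So there are two cases. Either it has no visit and is deflected by at most $\eta$, or this south end is an end of its first visit. In the second case that visit is the unique one which is not terminal. By \eqref{south}, no $f'$-geodesic has two south ends, and $\pi^{-1}(L)\cap W'=L\cap W'$. Thus $f'$ satisfies conditions (a) and (b) of Lemma \ref{moser}.

\medskip
\emph{Step 5. Conclusion.}
Multiply the two bends by $s$, and let $s$ decrease from $1$ to $0$. Step 4 applies for every $s$, because it used only those properties of the bends which Lemma \ref{bend} gives for all $s$. With the bends removed, multiply the collector, the lens and the splitter by $s$, and again let $s$ decrease to $0$. Now no geodesic has two visits, and \eqref{south} holds for every $s$. A south end belongs either to a visit or to a straight vertical line. So tameness and conditions (a), (b) hold along the whole path from $f'$ to $f$. After a smooth reparametrisation, Lemma \ref{moser} gives $k'$ and (i).

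For (ii), take a concentric ball $\B''$ strictly between $\B'$ and $\B$. For $z\in\B''$, consider the upward geodesic with state $j_+(z)$ at the splitter. Followed backwards, it continues an $f$-geodesic $\tilde\iota_+(z)$. Followed forwards, it goes round the loop and returns along the reversal of the line with state $\tau_Rj_+(z)$. It then continues as an $f$-geodesic which we write as $\sigma\tilde\iota_-(\bar z)$. Thus
$$\pi\tilde\iota_+(z)=\pi\sigma\tilde\iota_-(\bar z).$$
The maps $\tilde\iota_\pm$ are continuous. By Step 3 they are uniformly as close to $\iota_\pm$ as we wish. Brouwer's degree gives $\iota_\pm(\B')\subset\tilde\iota_\pm(\B'')\subset\iota_\pm(\B)$, and (ii) follows.
\end{proof}

\section{Nonexistence of proper geodesic lines}

\subsection{Splicing a compact family of geodesics}

\begin{prop}\label{all}
Let $f$ be admissible. Let $Z\subset X$ be compact and nonempty, and let $Z^+\supset Z$ be bounded and open, both invariant under $\sigma_f$. For all large $\rho$, all $j\in\mathbb N$ and all $\epsilon>0$, there is an admissible extension $f'$ of $f$ beyond $B_\rho$, with $\|f'-f\|_{C^j}<\epsilon$, such that
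$$\pi(Z)\subset\pi(Z^+\setminus Z).$$
\end{prop}

\begin{proof}
We describe sets of geodesics by their coordinates under a normalisation. Choose $r>\max_Z|q|$ so close to this maximum that $Z^+\cap X_r\ne\emptyset$. In this open set fix two separated balls $F_0$ and $F$. They and their reversals lie in $Z^+\setminus Z$.

The cotangent lift of stereographic projection identifies $X\setminus L$ with $\R^{2m}$. The set $Z_0=Z\cap\{\theta_n\ge0\}$ is compact in this chart, and $Z=Z_0\cup\sigma_0Z_0$. By Vitali's theorem there are disjoint round balls
$$Q_1,\dots,Q_M\subset\{|q|<r,\ 0<\theta_n<1\},$$
with radii at most that of $F_0$, whose interiors cover $Z_0$ except for a compact set of arbitrarily small volume. They are separated, since they lie over an open hemisphere.

Use a fine grid to cover the remaining compact set by the interiors of round balls
$$P_1,\dots,P_N\subset\{|q|<r\}\setminus L$$
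of one small radius. These may overlap, but their total volume is arbitrarily small. So we can arrange that $F$ contains disjoint balls $F_1,\dots,F_N$ of that radius. Slightly smaller concentric balls $Q_i'$ and $P_i'$ still cover $Z_0$.

By Lemma \ref{balls}(ii), change the normalisation inside $X_r$ so that $F_0,F_1,\dots,F_N$ lie in successive shells. Apply Proposition \ref{splice} with $\iota_+=P_N$ and $\iota_-=F_N$. We take a set $W$ which contains $\{|q|\le r\}$ and $F_0,\dots,F_{N-1}$, but not $F_N$. By (i), all these sets keep their coordinates in the new normalisation. We can therefore repeat with $(P_{N-1},F_{N-1})$, and so on down to $(P_1,F_1)$. By (ii), each geodesic of $P_i'$ is now joined to the reversal of a geodesic of $F_i$.

The balls $F_0,Q_1,\dots,Q_M$ have kept their coordinates, so they are still separated in $X_*$. Use Lemma \ref{balls}(ii) again to place them in successive shells. For $i=M,\dots,1$, apply Proposition \ref{splice} with $\iota_-=Q_i$, with $\iota_+$ the concentric ball in $F_0$ of the same radius, and with $W$ containing $F_0,Q_1,\dots,Q_{i-1}$. Each geodesic of $Q_i'$ is then joined to the reversal of a geodesic of $F_0$.

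Take each extension beyond a ball containing the previous support and meeting all the geodesics involved, with error $\epsilon/(M+N+1)$. Geodesics once joined remain joined. Hence $\pi(Z_0)\subset\pi(Z^+\setminus Z)$, and reversal gives the same for $\sigma_0Z_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For a tame $f$, a point $x$ and $t>0$, put
$$T_f(x,t)=\inf\big\{\text{length of }\gamma\text{ inside }B(x,3t):\ \gamma\text{ is an $f$-geodesic meeting }\overline{B(x,t)}\big\},$$
where length is Euclidean. If $f'$ extends $f$ beyond a ball containing $B(x,3t)$, then $T_{f'}(x,t)\ge T_f(x,t)$.

Let $f$ be admissible. Apply Proposition \ref{all}, with $Z$ the set of geodesics meeting $\overline{B(x,t)}$ and $Z^+$ the set of those meeting $B(x,2t)$. Every $f'$-geodesic meeting $\overline{B(x,t)}$ then passes through $B_\rho$ along an element of $Z$, and on another occasion along an element of $Z^+\setminus Z$. The second passage has length at least $t$ inside $B(x,3t)$. Therefore
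\begin{equation}\label{gain}
T_{f'}(x,t)\ge T_f(x,t)+t .
\end{equation}

Let $(x_i,t_i)_{i\ge0}$ be a sequence in which every pair in $\mathbb Q^n\times\mathbb Q_{>0}$ occurs infinitely often. Start from $f_0=0$. Choose admissible extensions $f_{i+1}$ of $f_i$ beyond $B_{\rho_i}$ which satisfy \eqref{gain} for $(x_i,t_i)$ and
$$\|f_{i+1}-f_i\|_{C^{j+i}}<2^{-i-2}\epsilon .$$
We take $\rho_i$ increasing to infinity, with $B(x_l,3t_l)\subset B_{\rho_i}$ for all $l\le i$. The limit $f$ is smooth and equals $f_i$ on $B_{\rho_i}$, and $\|f\|_{C^j}<\epsilon$. Each $f_i$ has compact support, so $f$ and all its derivatives tend to zero at infinity. The metric $e^{2f}g_0$ is complete because $f$ is bounded.

Let $\gamma$ be an $f$-geodesic which meets $\overline{B(x,t)}$, with $(x,t)$ rational. For all large $i$, it contains the whole arc in $B_{\rho_i}$ of an $f_i$-geodesic meeting $\overline{B(x,t)}$. So its length inside $B(x,3t)$ is at least $T_{f_i}(x,t)$, which tends to infinity by \eqref{gain}. Letting $\overline{B(x,t)}$ shrink to $\gamma(t_0)$ proves (i). In particular $\gamma$ is not proper.

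Finally, a bounded half of an $f$-geodesic would be a bounded half of an $f_i$-geodesic for large $i$. This is impossible because $f_i$ is tame, which proves (ii). \qed

\end{document}
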